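# Uniform bounds and exponential relaxation for the one-dimensional Boltzmann equation with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Boltzmann equation in one space and three velocity dimensions, on the torus or on the line with finite relative entropy. The kernels have no low-speed truncation and include hard spheres. We prove that every datum bounded by $M\langle v\rangle^{-k}$, $k>6$, generates a unique solution that obeys a bound of the same form uniformly in time. For positive kernels the solution converges uniformly to the Maxwellian. For hard spheres on the torus the convergence is exponential. No smallness, regularity or positive lower bound is assumed on the datum.

## 1. Introduction

Let $\Omega=\mathbb T=\mathbb R/\mathbb Z$ or $\Omega=\mathbb R$. We consider
$$\mathcal Tf:=\partial_tf+v_1\partial_xf=Q(f,f),\qquad f(0)=f_0\ge0,\qquad (x,v)\in\Omega\times\mathbb R^3. \tag{1.1}$$
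Here $Q(g,f)=Q^+(g,f)-\nu_gf$, with
$$Q^+(g,f)=\iint B\,g_*'f'\,d\sigma\,dv_*,\qquad \nu_g=\iint B\,g_*\,d\sigma\,dv_* .$$
As usual $u=v-v_*$, $v'=\frac{v+v_*}2+\frac{|u|}2\sigma$, $v_*'=\frac{v+v_*}2-\frac{|u|}2\sigma$, and $\cos\theta=\sigma\cdot u/|u|$.

### Previous results

Wynter [W, Theorem 1.2], completing and quantifying work of Biryuk, Craig and Panferov [BCP], proved global well-posedness for large data. His hypotheses include $B\le|u|\phi(|u|)$ with $\phi$ nonincreasing and integrable, which excludes hard spheres, and $B=0$ for small $|u|$. On $\mathbb T$ he bounds the density by $Ce^{Ct}$. For finite mass on $\mathbb R$ he shows that the density is bounded, and that it tends to zero for $W^{1,1}$ data.

The recent preprint [U] treats hard spheres. For data with polynomial velocity decay and finite relative entropy, it propagates pointwise bounds on every finite time interval and deduces global well-posedness. My comparison with [U] rests on its abstract and part of its introduction, so I cannot exclude an overlap in technique.

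The results I know that give a rate of convergence for large inhomogeneous data need an additional hypothesis. Some assume that the solution is bounded uniformly in time: see Desvillettes–Villani [DV], Gualdani–Mischler–Mouhot [GMM] and, at low regularity, He–Jiang–Kim–Lee–Park [HJKLP] and Lee [Le]. Others assume smallness, such as small relative entropy [DHWY] or closeness to a homogeneous solution [GMM].

### New results

We assume that $B=\Phi(|u|)\,b(\cos\theta)$, where $b\ge0$, $\int_{\mathbb S^2}b\,d\sigma=1$, and, for some $\phi_0,\phi_1>0$ and $a\in[0,1)$,
$$\Phi(r)/r\ \text{ is nonincreasing},\qquad \Phi(r)\le\phi_0r,\qquad \Phi(r)\ge\phi_1r^{-a}\ \text{ for }r\ge1. \tag{K}$$
The function $b$ may be unbounded. Examples are:

- hard spheres, $B=\mathrm{const}\cdot|u|$, with $a=0$;
- $\Phi=\min(r,r^\gamma)$ for $-1<\gamma\le1$;
- the model kernel $\Phi=r/(1+r\log^{1+\epsilon}(1+r))$ of [BCP, W], without its low-speed cutoff.

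Fix $k>6$ and put $\langle v\rangle=(1+|v|^2)^{1/2}$, $w=\langle v\rangle^k$, $\|f\|_l=\|\langle v\rangle^lf\|_{L^\infty}$. Let
$$\mu=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad \Lambda(r)=r\log r-r+1,\qquad \mathcal H(f)=\iint\mu\,\Lambda(f/\mu)\,dv\,dx .$$
A *solution* on $[0,T]$ is a nonnegative distributional solution $f\in C([0,T];L^1_{\rm loc})$ with $\sup_t\|f(t)\|_k<\infty$. A global solution is a solution on every $[0,T]$.

On $\mathbb T$ we always normalize $\iint(1,v,|v|^2)f_0=(1,0,3)$. This loses no generality for $f_0\ne0$, because Galilean transformations and scalings of $t,v,f$ preserve (K) and the class of hard-sphere kernels. Then $\mathcal H(f_0)\le5+\log\|f_0\|_k$, so finite entropy is automatic on $\mathbb T$.

**Theorem 1.** *Assume (K). Let $f_0\ge0$, $\|f_0\|_k<\infty$ and $\mathcal H(f_0)\le H$, where $1\le H<\infty$. Then (1.1) has a unique global solution. There are $C,\lambda>0$, depending only on $B,k,H$, such that the following hold.*

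**(i)** *For all $t\ge0$,*
$$\|f(t)\|_k\le C(1+\|f_0\|_k).$$
*If $a=0$, then $\|f(t)\|_k\le Ce^{-\lambda t}\|f_0\|_k+C$.*

**(ii)** *If $b>0$ a.e., then $\|f(t)-\mu\|_l\to0$ as $t\to\infty$ for every $0\le l<k$.*

**(iii)** *For hard spheres, $\|f(t)-\mu\|_k\to0$. If moreover $\Omega=\mathbb T$, then*
$$\|f(t)-\mu\|_k\le Ce^{-\lambda t}(1+\|f_0\|_k).$$

**Theorem 2.** *Assume (K) and $\Omega=\mathbb R$. If $f_0\ge0$, $\|f_0\|_k<\infty$ and $\iint(1+|x|+|v|^2)f_0<\infty$, then (1.1) has a unique global solution.*

Global well-posedness for hard spheres with finite relative entropy is due to [U]. To my knowledge, the following are new:

- the time-uniform bound (i), in place of the growth $Ce^{Ct}$ in [W] and the finite-time bounds in [U];
- the unconditional convergence in (ii) and (iii), with its exponential rate;
- well-posedness for the whole class (K), with $b$ merely integrable.

These theorems do not formally contain Wynter's, which allows unbounded data and kernels that vanish at low speed. I obtain no uniform bound in Theorem 2. Pure powers $|u|^\gamma$ with $\gamma<1$ are not covered. The constants in (i) are constructive, while (iii) uses compactness.

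### Method

We show that the loss term absorbs the gain term, up to the flux of an excess $h=(f-Ke^{-|v|^2/4})_+$ across the characteristic. The entropy makes the mass of $h$ small. An interaction functional then shows that this flux is small whenever little entropy is dissipated. Since the total dissipation is finite, finitely many such time intervals cover $[0,\infty)$.

Interaction functionals go back to Glimm [Gl], Bony [Bo] and Cercignani [Ce]. Using entropy to reduce to small mass is an idea of Crandall and Tartar [T]. Comparing gain and loss through the dissipation is as in DiPerna–Lions [DL]. The threshold $k>6$ is Carleman's in the homogeneous theory [Ca]. The changes of variables in Section 2 are of the type used in [ADVW].

## 2. A pointwise bound for the gain term

Fix $v$ and write $u=r\omega$ with $\omega\in\mathbb S^2$. Then
$$v'=v+r\alpha\xi,\qquad v_*'=v+r\alpha_*\xi_*,\qquad \alpha=\sin\tfrac\theta2,\quad\alpha_*=\cos\tfrac\theta2,$$
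where $\xi,\xi_*$ are orthogonal unit vectors. Let $\mathbb P$ and $\mathbb E$ refer to the probability measure $(4\pi)^{-1}b\,d\omega\,d\sigma$. By rotation invariance, $(\xi,\xi_*)$ is a uniformly distributed orthonormal pair, independent of $\theta$. For any integrand $\Psi\geq 0$,
$$\iint B\,\Psi\,d\sigma\,dv_*=\mathbb E\int_0^\infty\Psi\,\Phi(r)\,4\pi r^2dr .$$

Let $p(v)\ge0$, and let $\Gamma(\theta,\xi,\xi_*)\ge0$ satisfy $\mathbb E[\Gamma\mid\theta,\xi]\le\gamma(\theta)$. Substituting $r\mapsto r/\alpha$ and using $\Phi(r/\alpha)\le\Phi(r)/\alpha$ gives
$$\iint B\,\Gamma\,p'\,d\sigma\,dv_*\le\mathbb E[\gamma\alpha^{-4}]\,\nu_p(v). \tag{2.1}$$
The same holds with $(p',\alpha,\xi)$ replaced by $(p_*',\alpha_*,\xi_*)$.

**Lemma 1.** *There are $\kappa,\delta\in(0,1)$ and $C_1$, depending only on $k,b,\phi_0$, with the following property. If $0\le f\le M/w$ and $f\le A/w+h$, with $A\ge0$ constant and $h\ge0$, then*
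$$wQ^+(f,f)\le(\kappa M+C_1A)\,\nu_f+C_1MJ_h,\qquad J_h(v):=\int_{\langle z\rangle\ge\delta\langle v\rangle}|z_1-v_1|\,h(z)\,dz .$$

*Proof.* We have $\alpha^2+\alpha_*^2=1$, $0<\alpha<1$ almost surely, and $k-4>2$. So we can fix $\delta$ with
$$\kappa_1:=(1-\delta)^{-3k/2}\,\mathbb E[\alpha^{k-4}+\alpha_*^{k-4}]<1 .$$
Call a velocity $z$ *slow* if $\langle z\rangle<\delta\langle v\rangle$.

Suppose $v'$ is slow. Since $\xi_*\perp v'-v$, we have $|\xi_*\cdot v|=|\xi_*\cdot v'|\le\delta\langle v\rangle$. Also $r\alpha=|v-v'|\ge(1-\delta)\langle v\rangle$. Hence
$$\langle v_*'\rangle^2\ge(1-\delta)\big(\langle v\rangle^2+r^2\alpha_*^2\big)\ge(1-\delta)^3\langle v\rangle^2\alpha^{-2}.$$
The case of slow $v_*'$ is symmetric. By (2.1), for every $p\ge0$,
$$w\iint B\Big(1_{\{v'\text{ slow}\}}\frac{p'}{w_*'}+1_{\{v_*'\text{ slow}\}}\frac{p_*'}{w'}\Big)d\sigma\,dv_*\le\kappa_1\nu_p. \tag{2.2}$$
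Thus collisions with a slow velocity contribute at most $\kappa_1M\nu_f$ to $wQ^+(f,f)$.

In the remaining collisions $w/w'\le\delta^{-k}$ and $w/w_*'\le\delta^{-k}$. Let $0<\eta\le\frac12$. We distinguish three cases.

(a) *$\min(\alpha,\alpha_*)<\eta$.* If $\alpha_*<\eta$, use $wf_*'\le\delta^{-k}M$ and (2.1), noting that $\alpha^{-4}\le2$. The other case is symmetric. The contribution is at most
$$2\delta^{-k}\,\mathbb P(\min(\alpha,\alpha_*)<\eta)\,M\nu_f .$$

(b) *$|\xi_1|<\eta$ and $|\xi_{*1}|<\eta$.* Given $\xi$, we have $\xi_{*1}=(1-\xi_1^2)^{1/2}\cos\psi$ with $\psi$ uniform. So this event has conditional probability at most $2\eta$. If $\alpha\ge\alpha_*$, use $wf_*'\le\delta^{-k}M$ and (2.1) with $\alpha^{-4}\le4$. Together with the symmetric case, the contribution is at most $8\eta\delta^{-k}M\nu_f$.

Fix $\eta$ so small that $\kappa_1$ and the coefficients in (a) and (b) add up to some $\kappa<1$.

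(c) *$\alpha,\alpha_*\ge\eta$ and, say, $|\xi_1|\ge\eta$.* Here $wf'f_*'\le\delta^{-k}(Af_*'+Mh')$. By (2.1), the first term contributes at most $\delta^{-k}\eta^{-4}A\nu_f$. For the second, apply (2.1) to the restriction of $h$ to those $z$ that are not slow and satisfy $|z_1-v_1|\ge\eta|z-v|$. This gives at most $\delta^{-k}\eta^{-5}\phi_0MJ_h$. The case $|\xi_{*1}|\ge\eta$ is symmetric. ∎

Take $h=0$ and $A=M$, and apply the lemma to $|f|$ and to $1/w$. This gives
$$w|Q^+(f,f)|\le C\|f\|_k\,\nu_{|f|},\qquad w|Q^+(g,f)|\le C\|f\|_k\|g\|_k\min(\langle v\rangle,\sup\Phi). \tag{2.3}$$
The loss term obeys the same bounds. In particular, solutions are Lipschitz along almost every characteristic, so the chain rule and Duhamel's formula apply. On $\mathbb T$ they conserve mass, momentum and energy.

## 3. Estimates that depend only on the entropy

In this section $f$ is a solution on $[0,T]$ with data as in Theorem 1, and $I\subset[0,T]$ is a compact interval.

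### 3.1. Entropy

Put
$$\mathsf d(t,x)=\iiint B\big(\sqrt{f'f_*'}-\sqrt{ff_*}\big)^2d\sigma\,dv_*\,dv,\qquad D(t)=\int_\Omega\mathsf d\,dx .$$
For $L\ge1$, let $\zeta=e^{-|x|/L}$ on $\mathbb R$ and $\zeta=1$ on $\mathbb T$. If $0\le\mathsf e(x,v)\le C\langle v\rangle^{2-k}$, splitting at $|v|=\sqrt L$ gives
$$\Big|\iint\zeta'v_1\mathsf e\Big|\le L^{-1/2}\iint\zeta\mathsf e+C'L^{(6-k)/2}. \tag{3.1}$$

**Lemma 2.** *For $s\le t$, $\ \mathcal H(f(t))+\int_s^tD\le\mathcal H(f(s))\le H$.*

*Proof.* Let $f_\epsilon=f+\epsilon\mu$ and $\ell=\log(f_\epsilon/\mu)$, so that $|\ell|\le|\log\epsilon|+C\langle v\rangle^2$. Then $\mathcal T[\mu\Lambda(f_\epsilon/\mu)]=Q(f,f)\ell$. By (2.3) and $k>6$, replacing $Q(f,f)$ by $Q(f_\epsilon,f_\epsilon)$ changes $\int Q\ell\,dv$ by $O(\epsilon|\log\epsilon|)$, uniformly in $(t,x)$.

Symmetrize as usual, use $\frac14(r-r')\log(r/r')\ge(\sqrt r-\sqrt{r'})^2$, and let $\epsilon\to0$ with Fatou's lemma. For $\mathsf e=\mu\Lambda(f/\mu)\le C\langle v\rangle^{2-k}$ we obtain
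$$\partial_t\int\mathsf e\,dv+\partial_x\int v_1\mathsf e\,dv+\mathsf d\le0. \tag{3.2}$$
Integrate against $\zeta$, apply (3.1) and Gronwall's lemma, and let $L\to\infty$. ∎

For the rest of this section, constants do not depend on $T$ or on $\sup_t\|f(t)\|_k$. They depend on the parameter $K$ below only when written $C_K$.

Let $m(v)=e^{-|v|^2/4}$. For $K\ge e$ define
$$h=(f-Km)_+,\qquad F=f\,1_{\{f>Km\}}\ge h .$$
Where $f>Km$ we have $\mu\Lambda(f/\mu)\ge f\,(\log K+|v|^2/4)$. Therefore, at all times,
$$\iint F\le\varepsilon_K:=\frac H{\log K},\qquad\iint\langle v\rangle^2F\le4H. \tag{3.3}$$
Next, $|r'-r|\le(\sqrt{r'}-\sqrt r)^2+2\sqrt r\,|\sqrt{r'}-\sqrt r|$. By Cauchy–Schwarz, for any measurable $E\subset\Omega\times\mathbb R^3$,
$$\iint_E|Q(f,f)|\le D+2\Big(D\iint_Ef\nu_f\Big)^{1/2}. \tag{3.4}$$

### 3.2. Counting crossings

Let $\iota=1$ on $\mathbb T$ and $\iota=0$ on $\mathbb R$. Write $|\cdot|_1$ for the norm of $L^1(\Omega)$.

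**Lemma 3.** *Let $p,\tilde p\in C(I;L^1(\Omega))$ be bounded. Suppose $(\partial_t+c\partial_x)p=S$ and $(\partial_t+\tilde c\partial_x)\tilde p=\tilde S$, with $c,\tilde c\in\mathbb R$ and $S,\tilde S\in L^1(I\times\Omega)$. Then*
$$|c-\tilde c|\,\Big|\int_I\Big(\int p\tilde p-\iota\int p\int\tilde p\Big)dt\Big|\le\frac12\sum_{t\in\partial I}|p|_1|\tilde p|_1+\frac12\int_I\big(|S|_1|\tilde p|_1+|p|_1|\tilde S|_1\big)dt .$$

*Proof.* On $\mathbb R$ let $\varsigma(x)=\frac12\operatorname{sgn}x$. On $\mathbb T$ let $\varsigma(x)=\frac12-x$ for $0<x<1$. Then $|\varsigma|\le\frac12$ and $\varsigma'=\delta_0-\iota$. For a mollification $\varsigma_\epsilon$,
$$\frac d{dt}\iint\varsigma_\epsilon(x-y)p(x)\tilde p(y)=(c-\tilde c)\iint\varsigma_\epsilon'(x-y)\,p\tilde p+\iint\varsigma_\epsilon(x-y)(S\tilde p+p\tilde S).$$
Integrate over $I$ and let $\epsilon\to0$. ∎

We deduce an estimate along lines. Let $0\le p(t,x,z)\le C/w(z)$, with $p(t)$ bounded in $L^1_{x,z}$ and $\mathcal Tp\in L^1_{t,x,z}$. Let $c\in\mathbb R$ and $0\le\psi(z)\le|z_1-c|$. Then for a.e. $y$,
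$$\Big|\int_I\!\int\psi\,p(t,y+ct,z)\,dz\,dt-\iota\int_I\!\iint\psi p\Big|\le\sup_I\|p\|_{L^1}+\frac12\int_I\|\mathcal Tp\|_{L^1}\,dt. \tag{3.5}$$
To see this, apply Lemma 3 to $p(\cdot,\cdot,z)$ and $\chi(x-ct)$, where $\chi$ is an arbitrary bounded probability density. Multiply by $\psi(z)/|z_1-c|$ and integrate in $z$.

Below we use (3.5) for each $v$ on intervals with rational endpoints. By Fubini's theorem and continuity in the endpoints, the resulting estimates hold for a.e. $(y,v)$ simultaneously for all $I$.

### 3.3. Collisions of the excess

We have $\mathcal Th=1_{\{f>Km\}}Q(f,f)$. For $R>0$ put
$$\chi_R=1_{\{\langle v\rangle\ge R\}},\qquad q_R(t)=\iint\chi_R|\mathcal Th| .$$

**Lemma 4.** *There is $K_0=K_0(b,\phi_0,H)$ such that, for all $K\ge K_0$, $R>0$ and $I$,*
$$\int_Iq_R\le C_K\Big(\big(1+|I|/R\big)\int_ID\Big)^{1/2}.$$

*Proof.* Let $X_R=\int_I\iint\chi_RF\nu_f$. This is finite by (3.3), because $\nu_f\le C\|f\|_k\langle v\rangle$. By (3.4),
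$$\int_Iq_R\le\int_ID+2\Big(X_R\int_ID\Big)^{1/2}\le2H+X_R. \tag{3.6}$$
Since $\int_ID\le H$, it suffices to prove $X_R\le C_K(1+|I|/R)$.

*Step 1: reduction to pairs.* Define
$$G=\big(\sqrt{ff_*}-K\sqrt{mm_*}\big)_+,\qquad W=K(Fm_*+mF_*),\qquad\Xi=1_{\{\langle v\rangle^2+\langle v_*\rangle^2\ge R^2\}} .$$
From $f\le Km+h$ we get $Ff_*\le hh_*+W$, and also $G^2\le(ff_*-K^2mm_*)_+\le hh_*+W$. If $h,h_*>0$, Cauchy–Schwarz gives $\sqrt{ff_*}\ge\sqrt{hh_*}+K\sqrt{mm_*}$. Hence $hh_*\le G^2$ everywhere.

Moreover $\chi_R\le\Xi$, and
$$\Xi\,|u|\le3\langle v\rangle^2\langle v_*\rangle^2/R. \tag{3.7}$$
By (3.3), $\iiint\Xi|u|W\,dv\,dv_*\,dx\le C_K/R$. Consequently
$$\iint\chi_RF\nu_f\le Z+C_K/R,\qquad Z:=\iiint\Phi(|u|)\,\Xi\,G^2\,dv\,dv_*\,dx<\infty .$$

*Step 2: collisions are controlled by crossings.* Since $b$ is integrable, there is $\eta_0>0$ such that
$$\int_{|\sigma_1|<\eta_0}b(\omega\cdot\sigma)\,d\sigma\le\tfrac14\qquad\text{for all }\omega\in\mathbb S^2 .$$
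Since $m'm_*'=mm_*$, we have
$$G^2\le2G(v',v_*')^2+2\big(\sqrt{f'f_*'}-\sqrt{ff_*}\big)^2 .$$
The pre-postcollisional change of variables preserves $B$ and $\Xi$, and exchanges $u/|u|$ with $\sigma$. So the part of $Z$ where $|u_1|<\eta_0|u|$ is at most $\frac12Z+2D$. On the other part, $\Phi(|u|)\le\phi_0|u_1|/\eta_0$. Therefore
$$\iint\chi_RF\nu_f\le\frac{2\phi_0}{\eta_0}\iiint\Xi\,|u_1|\,hh_*+4D+\frac{C_K}R. \tag{3.8}$$

*Step 3: closing the estimate.* Apply Lemma 3 to $h(\cdot,\cdot,v)$ and $h(\cdot,\cdot,v_*)$. Multiply by $\Xi$ and integrate in $v,v_*$. By (3.3) and (3.7),
$$\int_I\iiint\Xi|u_1|hh_*\le\varepsilon_K^2+\frac{48H^2|I|}R+\int_I\iint\Xi\,|\mathcal Th(v)|_1\,|h(v_*)|_1\,dv\,dv_*\,dt. \tag{3.9}$$
Choose $K_0\ge e$ so that $2\phi_0\varepsilon_K/\eta_0\le\frac14$ for $K\ge K_0$.

The last term of (3.9) is at most $\varepsilon_K\int_Iq_1$. For $R=1$, (3.6), (3.8) and (3.9) thus give $X_1\le C_K(1+|I|)+\frac14X_1$. So both $X_1$ and $\int_Iq_1$ are at most $C_K(1+|I|)$. This also settles $R\le1$, where $X_R=X_1$.

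For $R\ge1$, use $\Xi\le\chi_{R/2}(v)+\chi_{R/2}(v_*)$. The last term of (3.9) is then at most $\varepsilon_K\int_Iq_{R/2}+16HR^{-2}\int_Iq_1$. Hence
$$X_R\le C_K(1+|I|/R)+\tfrac14X_{R/2}.$$
Induction over dyadic ranges of $R$ finishes the proof. ∎

**Lemma 5 (small flux).** *Let $K\ge K_0$. For a.e. $(y,v)$ and all $I$ with $|I|\le\langle v\rangle^a$,*
$$\int_IJ_h(t,y+tv_1,v)\,dt\le\varepsilon_K+C\varepsilon_K^{(1-a)/2}+C_K\Big(\int_ID\Big)^{1/2}.$$

*Proof.* Use (3.5) with $c=v_1$, $\psi=|z_1-v_1|$, $p=\chi_Rh$ and $R=\delta\langle v\rangle$. On the support of $p$ we have $|I|\psi\le2\delta^{-2}\langle z\rangle^{1+a}$. By Hölder's inequality and (3.3), the term containing $\iota$ is at most $C\varepsilon_K^{(1-a)/2}$. Finally $|I|/R\le1/\delta$, so Lemma 4 bounds the source term. ∎

### 3.4. Damping along characteristics

**Lemma 6.** *There are $c_2,C_2>0$, depending only on $\phi_0,\phi_1,a,H$, such that for a.e. $(y,v)$ and all $I$,*
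$$\int_I\nu_f(t,y+tv_1,v)\,dt\ge c_2\langle v\rangle^{-a}|I|-C_2 .$$

*Proof.* In this proof take $K=e^{4H}$, so that $\varepsilon_K=\frac14$. Let
$$\Sigma=\{z:\ |z|\le\rho,\ |z_1-v_1|\ge1/\rho\}. \tag{3.10}$$
Choose $\rho\ge1$, independent of $v$, so that $K\int_{\Sigma^c}m\le\frac14$. Put $p=1_\Sigma\,(\mu/2-f)_+$. We claim that
$$\tfrac12\int_\Sigma\mu-\iota\iint p\ge c_0(H)>0 .$$
On $\mathbb R$ this is clear, since $\mu\le m$. On $\mathbb T$ the left side equals $\iint_{\mathbb T\times\Sigma}\min(f,\mu/2)$. On $\Sigma$ we have $\min(f,\mu/2)\ge c(H)\min(f,Km)$. Since $f$ has mass one, $\iint_{\mathbb T\times\Sigma}\min(f,Km)\ge1-\frac14-\frac14$. This proves the claim.

Let $E=\{(x,z):z\in\Sigma,\ f<\mu/2\}$. Since $\Lambda\ge\frac17$ on $[0,\frac12]$, we have $\|p\|_{L^1}\le\iint_E\mu\le7H$. Also
$$\iint_Ef\nu_f\le K\iint_E\mu\,\nu_m+\iint h\,\nu_\mu\le C .$$
As $\mathcal Tp=-1_EQ(f,f)$, (3.4) gives $\int_I\|\mathcal Tp\|_{L^1}\le C(1+|I|^{1/2})$.

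Now use $f\ge\mu/2-p$ on $\Sigma$, and (3.5) with $\psi=1_\Sigma/\rho$:
$$\int_I\int_\Sigma f(t,y+tv_1,z)\,dz\,dt\ge c_0|I|-C(1+|I|^{1/2})\ge\tfrac12c_0|I|-C' .$$
For $z\in\Sigma$ we have $1/\rho\le|v-z|\le2\rho\langle v\rangle$. By (K), $\Phi(r)\ge\phi_1\min(r,r^{-a})$. So $\Phi(|v-z|)\ge c\langle v\rangle^{-a}$ on $\Sigma$, and the lemma follows. ∎

## 4. Uniform bounds, existence and uniqueness

### 4.1. The bounds in Theorem 1(i)

Let $f$ be a solution on $[0,T]$, and put $M(t)=\|f(t)\|_k$. With $A=K\|m\|_k$ we have $f\le A/w+h$.

Fix $t_0\le t\le t_1$ and let $\overline M=\sup_{[t_0,t_1]}M$. Along a characteristic set $\mathcal E(s)=\exp(-\int_s^t\nu_f)$. Since $\int_{t_0}^t\mathcal E\nu_f\,ds\le1$, Duhamel's formula and Lemma 1 give
$$wf(t)\le\mathcal E(t_0)M(t_0)+\kappa\overline M+C_1A+C_1\overline M\int_{t_0}^t\mathcal EJ_h\,ds .$$
Starting from $t$ and going backwards, cut $[t_0,t]$ into intervals of length $\langle v\rangle^a$, the last possibly shorter. Lemmas 5 and 6 give
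$$\int_{t_0}^t\mathcal EJ_h\,ds\le\frac{e^{C_2}}{1-e^{-c_2}}\Big[\varepsilon_K+C\varepsilon_K^{(1-a)/2}+C_K\Big(\int_{t_0}^{t_1}D\Big)^{1/2}\Big].$$

The constants $\kappa,C_1,c_2,C_2,C$ do not depend on $K$. Choose first $K\ge K_0$ large and then $d_0>0$ small, so that the right side is at most $(1-\kappa)/(2C_1)$ whenever $\int_{t_0}^{t_1}D\le d_0$. On any such interval, with $\kappa_2=(1+\kappa)/2$,
$$wf(t)\le\mathcal E(t_0)M(t_0)+\kappa_2\overline M+C_1A. \tag{4.1}$$
Hence $\overline M\le(M(t_0)+C_1A)/(1-\kappa_2)$, however long the interval is. By Lemma 2, $[0,T]$ is a union of at most $1+H/d_0$ consecutive such intervals. This proves $M(t)\le C(1+M(0))$.

Now let $a=0$. Choose $\tau$ with $\kappa_3:=e^{C_2-c_2\tau}+\kappa_2<1$. For $t_0\le s\le t_1-\tau$, (4.1) applied on $[s,t_1]$ and Lemma 6 give
$$\sup_{[s+\tau,t_1]}M\le\kappa_3\sup_{[s,t_1]}M+C_1A .$$
Iterating, $M(t)\le Ce^{-\lambda(t-t_0)}M(t_0)+C$ on $[t_0,t_1]$. Composing at most $1+H/d_0$ of these estimates proves the second bound in (i).

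### 4.2. Existence and uniqueness

First let $\Phi$ be bounded. By (2.3), the contraction principle solves $\mathcal Tf=Q^+(|f|,|f|)-\nu_{|f|}f$ for a time depending only on $\|f_0\|_k$ and the kernel. Duhamel's formula shows that $f\ge0$. By Section 4.1 the solution is global.

In general, let $f_n$ be the solution for $\Phi_n=\min(\Phi,n)$, where $n\ge\phi_1$. These kernels satisfy (K) with the same constants. So the bounds of Section 4.1 are uniform in $n$.

We use Di Blasio's stability argument [DB]. Let $f,\tilde f\ge0$, $g=f-\tilde f$, and $\psi=\langle v\rangle^2\operatorname{sgn}g$. Conservation of energy in collisions gives
$$\begin{aligned}\int\big(Q(f,f)-Q(\tilde f,\tilde f)\big)\psi\,dv&=\frac12\iiint B\,g\,(f+\tilde f)_*\,(\psi'+\psi_*'-\psi-\psi_*)\\&\le\iiint B\,|g|\,(f+\tilde f)_*\langle v_*\rangle^2\le C\|f+\tilde f\|_k\int\langle v\rangle^2|g|\,dv .\end{aligned}$$
The last step uses $k>6$.

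Take $f=f_n$ and $\tilde f=f_j$ with $j>n$. The difference of the kernels adds an error of at most
$$\omega_n=C\iint_{\phi_0|u|>n}\frac{|u|\,(\langle v\rangle^2+\langle v_*\rangle^2)}{ww_*}\,dv\,dv_*,$$
and $\omega_n\to0$. By (3.1) and Gronwall's lemma,
$$\sup_{[0,T]}\iint\zeta\langle v\rangle^2|f_n-f_j|\le C_T\big(L^{(6-k)/2}+L\omega_n\big).$$
Choosing $L$ large and then $n$ large shows that $(f_n)$ is Cauchy in $C([0,T];L^1_{\rm loc})$. By the uniform bounds, the limit is a solution and satisfies (i).

For two solutions with the same kernel and datum, the same estimate holds with $\omega_n=0$. Letting $L\to\infty$ gives uniqueness. ∎

## 5. Convergence to equilibrium

We regard functions on $\mathbb T$ as periodic functions on $\mathbb R$, and put
$$[g]=\sup_{y\in\mathbb R}\int_y^{y+1}\!\!\int\langle v\rangle|g|\,dv\,dx .$$

### 5.1. Convergence in a weak norm

The next lemma follows the compactness method of Lions [Li]. It uses three known facts.

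- If $f_n$ and $\mathcal Tf_n$ are bounded in $L^2_{\rm loc}$, then $\int f_n\psi\,dv$ is relatively compact in $L^2_{\rm loc}(dt\,dx)$ for each $\psi\in C_c(\mathbb R^3)$ [GLPS].
- The gain operator $Q_0^+$ with $B\equiv1$ satisfies $\|Q_0^+(f,f)\|_{\dot H^1}\le C\|\langle v\rangle^2f\|_{L^2}^2$ [BD].
- If $0\le f\in L^1(\langle v\rangle^2dv)$ and $f'f_*'=ff_*$ a.e., then $f$ is a Maxwellian or zero (see [V]).

**Lemma 7.** *Let $b>0$ a.e. Let $f_n$ be solutions on $[0,1]$ with data as in Theorem 1, with the same $H$. Suppose $\sup_{n,t}\|f_n(t)\|_k<\infty$ and that their dissipations satisfy $\int_0^1D_n\to0$. Then $\sup_{t\in[0,1]}[f_n(t)-\mu]\to0$.*

*Proof.* The hypotheses are preserved by translating in $x$ and by passing to subsequences. So it suffices to find a subsequence converging to $\mu$ in $C([0,1];L^1_{\rm loc})$.

By velocity averaging, there is a subsequence such that, for a.e. $(t,x)$, $f_n(t,x,\cdot)\rightharpoonup f(t,x,\cdot)$ weakly-$*$ and $\mathsf d_n(t,x)\to0$. Fix such a point. Since $B>0$ a.e., dominated convergence gives
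$$f_n'f_{n*}'-f_nf_{n*}\to0\quad\text{in }L^1\big((1+B)\,d\sigma\,dv_*\,dv\big).$$
Tensor products pass to weak limits, so $f'f_*'=ff_*$. Hence $f(t,x,\cdot)$ is a Maxwellian or zero.

We also get $Q_0^+(f_n,f_n)-4\pi f_n\int f_n\,dv\to0$ in $L^1_v$, and the first term is relatively compact in $L^1_{\rm loc}$. Thus $f_n\to f$ in $L^1_v$ if $\int f\,dv>0$. If $\int f\,dv=0$, this convergence is immediate. By dominated convergence, $f_n\to f$ and $\mathcal Tf_n\to0$ in $L^1_{\rm loc}([0,1]\times\mathbb R\times\mathbb R^3)$. It follows that $\mathcal Tf=0$ and that $f_n\to f$ in $C([0,1];L^1_{\rm loc})$.

It remains to identify $f$. Two points $P=(t,x)$ and $\bar P=(\bar t,\bar x)$ with $t\ne\bar t$ are joined by a characteristic with $v_1=(x-\bar x)/(t-\bar t)$. So, for a.e. pair of points, $f(P,v_1,\cdot)=f(\bar P,v_1,\cdot)$ as functions of $(v_2,v_3)$. Therefore either $f=0$, or $f>0$ has constant temperature and constant transverse mean velocity.

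In the second case, $f=\mu_1(v)\exp(V_0(P)+V_1(P)v_1)$ for a fixed Maxwellian $\mu_1$, and $V=(V_0,V_1)$ satisfies
$$(V(P)-V(\bar P))\cdot(P-\bar P)=0\qquad\text{for a.e. }(P,\bar P).$$
Choose three non-collinear points $\bar P$ for which this holds for a.e. $P$, and subtract one of the three identities from the other two. This shows that $V$ is affine. Its linear part is then antisymmetric, so
$$f=\mu_2(v)\,e^{\beta(x-tv_1)}$$
for a Maxwellian $\mu_2$ and a constant $\beta$. Boundedness in $x$ forces $\beta=0$.

Thus $f$ does not depend on $(t,x)$. The conservation laws on $\mathbb T$, or the bound $\mathcal H(f)\le H$ on $\mathbb R$, give $f=\mu$. ∎

### 5.2. From the weak norm to uniform norms

Let $f$ be the solution of Theorem 1, with $\sup_t\|f(t)\|_k\le M$. Put
$$g=f-\mu,\qquad N(s)=\sup_{t\ge s}\|g(t)\|_k,\qquad N_1(s)=\sup_{t\ge s}[g(t)] .$$
The next lemma plays the role of Guo's $L^2$–$L^\infty$ estimate [Gu]. Its constants depend on $f$ only through $M$ and $H$.

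**Lemma 8.** *For $0\le l<k$ and $\epsilon>0$ there are $\tau$ and $C_\epsilon$ such that, for all $s\ge0$,*
$$\sup_{t\ge s+\tau}\|g(t)\|_l\le\epsilon N(s)+C_\epsilon N_1(s). \tag{5.1}$$
*For hard spheres there are $\kappa_4<1$, $\tau_1$ and $C$ such that*
$$N(s+\tau_1)\le\kappa_4N(s)+CN_1(s). \tag{5.2}$$

*Proof.* Write $N=N(s)$. For $|v|>R$ we have $\langle v\rangle^l|g|\le R^{l-k}N$. So for (5.1) it suffices to bound $|g|$ on $\{|v|\le R\}$, for each fixed $R$ and with an arbitrarily small coefficient of $N$. We have
$$\mathcal Tg+\nu_fg=\mathcal R:=Q^+(f,f)-Q^+(\mu,\mu)-\mu\nu_g,$$
and
$$|f'f_*'-\mu'\mu_*'|\le C\min\Big(\frac N{w'w_*'},\ |g'|+|g_*'|\Big).$$
Use the first bound where $\min(\alpha,\alpha_*)<\eta$ and the second elsewhere. By (2.1), for $|v|\le R$,
$$|\mathcal R|\le C_R\,\mathbb P(\min(\alpha,\alpha_*)<\eta)\,N+C\eta^{-4}\nu_{|g|}.$$
With $\Sigma$ as in (3.10), $\nu_{|g|}\le C_RN/\rho+C_R\,\rho\int_\Sigma|g|\,dz$. Given $\epsilon'>0$, choose $\eta$ and then $\rho$ to obtain
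$$|\mathcal R|\le\epsilon'N+C_{\epsilon'}\int_\Sigma|g|\,dz .$$
For $t\ge s+\tau$, Duhamel's formula and Lemma 6 now give
$$|g(t,x,v)|\le\big(e^{C_2-c_2\langle R\rangle^{-a}\tau}+\tau\epsilon'\big)N+C_{\epsilon'}\int_{t-\tau}^t\!\int_\Sigma|g|\big(t',x-(t-t')v_1,z\big)\,dz\,dt' .$$
Choose $\tau$ and then $\epsilon'$ to make the coefficient of $N$ as small as required.

To bound the last integral for $x\in[j,j+1]$, apply (3.5) on $\mathbb R$ with $\psi=1_\Sigma/\rho$ and $p=\chi(x)1_\Sigma|g|$. Here $0\le\chi\le1$ is $1$-Lipschitz, equals $1$ on $[j-R\tau,j+1+R\tau]$, and vanishes at distance at least $1$ from that interval. We have $|\mathcal Tp|\le\rho|\chi'||g|+\chi|Q(f,f)|$, and
$$\int|Q(f,f)|\,dv=\int|Q(f,g)+Q(g,\mu)|\,dv\le C\int\langle v\rangle|g|\,dv .$$
So the last integral is at most $CN_1(s)$, uniformly in $j$. This proves (5.1).

For hard spheres, $\nu_\mu$ is comparable to $\langle v\rangle$. Fix $l\in(6,k)$ and write
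$$\mathcal Tg+\nu_\mu g=Q^+(g,\mu)+Q^+(\mu,g)-\mu\nu_g+Q(g,g).$$
By the first bound in (2.3), the last two terms are at most $C\|g\|_l\,\nu_\mu/w$ in absolute value.

For fixed $v$, split $\mu$ into its slow part and the remainder $\tilde\mu$. By (2.2), the slow part contributes at most $\kappa_1\|g\|_k\nu_\mu/w$ to the two gain terms. Since $\|\tilde\mu\|_l\le C\langle v\rangle^{l-k}$, the second bound in (2.3), with $l$ in place of $k$, shows that $\tilde\mu$ contributes at most $C\|g\|_l\,\nu_\mu/w$. Hence
$$w\,|\mathcal Tg+\nu_\mu g|\le(\kappa_1\|g\|_k+C\|g\|_l)\,\nu_\mu .$$
Duhamel's formula from time $s+\tau$, together with (5.1), gives
$$N(s+\tau+\tau')\le\big(e^{-\tau'\inf\nu_\mu}+\kappa_1+C\epsilon\big)N(s)+CC_\epsilon N_1(s).$$
Taking $\epsilon$ small and $\tau'$ large proves (5.2). ∎

### 5.3. Proof of Theorem 1(ii) and (iii)

By Lemma 2, $\int_t^{t+1}D\to0$. By (i) and Lemma 7, $N_1(s)\to0$. Now (5.1) gives (ii). For hard spheres, (5.2) gives $\lim N\le\kappa_4\lim N$, so $N(s)\to0$.

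It remains to prove the rate for hard spheres on $\mathbb T$. By (i) with $a=0$, there are $M_*$ and $\lambda_1$, depending only on $B,k,H$, such that
$$\|f(t)\|_k\le M_*\qquad\text{for }t\ge t_*:=\lambda_1^{-1}\log(1+\|f_0\|_k).$$
We first consider the class of solutions with $\mathcal H(f_0)\le H$ and $\|f(t)\|_k\le M_*$ for all $t\ge0$.

*Uniform decay in this class.* Some unit interval in $[0,n]$ has $\int D\le H/n$. By Lemma 7, $\inf_{t\le n}[g(t)]\to0$ as $n\to\infty$, uniformly in the class.

On $\mathbb T$, for sequences with $\|f\|_k\le M_*$, dominated convergence shows that $[f-\mu]\to0$ if and only if $\mathcal H(f)\to0$. Since $\mathcal H$ is nonincreasing in time, $N_1(s)\to0$ uniformly. Iterating (5.2) shows that $N(s)\to0$ uniformly.

*The rate.* We use the following case of [GMM, Theorem 4.2]. For hard spheres and $\ell>2$, the operator $-v\cdot\nabla_x+Q(\mu,\cdot)+Q(\cdot,\mu)$ generates a strongly continuous semigroup $S_t$ on $L^1(\mathbb T^3\times\mathbb R^3;\langle v\rangle^\ell)$. There are $C,\lambda_0>0$ such that $\|S_tg\|\le Ce^{-\lambda_0t}\|g\|$ whenever $\iint(1,v,|v|^2)g=0$.

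Choose $2<\ell<k-4$. In this space $g(s)$ has norm at most $CN(s)$. By (2.3), $Q(g,g)(t)$ has norm at most $CN(s)^2$ for $t\ge s$. Both have zero mass, momentum and energy. Duhamel's formula for $S_t$ applies, because after mollification in $x$ the function $g$ is a classical solution in this space. It yields
$$N_1(s+t)\le Ce^{-\lambda_0t}N(s)+CN(s)^2 .$$
Combining this with (5.2),
$$N(s+t+\tau_1)\le\big(\kappa_4+Ce^{-\lambda_0t}+CN(s)\big)N(s).$$
Fix $t$ large. By the uniform decay, the factor in parentheses is at most $(1+\kappa_4)/2$ for $s\ge s_0(B,k,H)$. Therefore $N(s)\le Ce^{-\lambda_2s}$ throughout the class.

For a general solution, apply this from time $t_*$. With $\lambda=\min(\lambda_1,\lambda_2)$ and $t\ge t_*$,
$$\|g(t)\|_k\le Ce^{-\lambda(t-t_*)}\le Ce^{-\lambda t}(1+\|f_0\|_k).$$
For $t\le t_*$ the same bound follows from (i). This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

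Let $f$ be a solution on $[0,T]$. The local conservation laws and (3.1), with $\mathsf e=\langle v\rangle^2f$, give
$$\iint\langle v\rangle^2f(t)\le E_0:=\iint\langle v\rangle^2f_0 .$$
The proof of (3.2) did not use finiteness of $\mathcal H$, so (3.2) still holds with $\mathsf e=\mu\Lambda(f/\mu)$. Put $\hat\mu=e^{-|x|}\mu$ and
$$\hat{\mathsf e}=\hat\mu\,\Lambda(f/\hat\mu)=\mathsf e-\mu+\hat\mu+|x|f\ge0 .$$
This function is integrable at $t=0$. By (3.2) and local conservation of mass,
$$\frac d{dt}\iint\zeta\hat{\mathsf e}+\int\zeta\mathsf d\le\iint\zeta'v_1(\mathsf e-\mu)+\iint(\zeta|x|)'\,v_1f .$$
The last term is at most $E_0$, because $|(\zeta|x|)'|\le1$.

We have $|\mathsf e-\mu|\le C\langle v\rangle^{2-k}$, and $\mathsf e-\mu\to0$ as $f\to0$, locally uniformly in $v$. So for every $\epsilon>0$,
$$\int|v|\,|\mathsf e-\mu|\,dv\le\epsilon+C_\epsilon\int f\,dv .$$
The term with $\zeta'$ is therefore at most $2\epsilon+C_\epsilon E_0/L$. Letting $L\to\infty$ and then $\epsilon\to0$ gives
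$$\iint\hat{\mathsf e}(t)+\int_0^tD\le H_T:=1+\iint\hat{\mathsf e}(0)+E_0T .$$

Since $\hat\mu\le\mu$, (3.3) holds with $H_T$ in place of $H$. Lemmas 4 and 5 used the entropy only through (3.3) and $\int D\le H$, so they remain valid. On $[0,T]$ the conclusion of Lemma 6 holds trivially with $c_2=1$ and $C_2=T$.

Section 4.1 now bounds $\sup_{[0,T]}\|f\|_k$ in terms of $T$, $f_0$, $k$, $b$ and the constants in (K). Section 4.2 then gives existence and uniqueness. ∎
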